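# Parabolic PDEs whose drift is a random noise in the plane: diffusive behavior in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic equations in the plane whose drift is a small isotropic random field with finite range of dependence, such as a mollified white noise. The drift need not be Gaussian, a gradient or divergence free. For almost every realization, the associated diffusion satisfies an invariance principle with a deterministic positive variance, and the equation homogenizes to the heat equation. The corresponding results of Bricmont–Kupiainen and Sznitman–Zeitouni hold in dimensions $d\ge3$. Dimension two is critical, and the noise felt at scale $R$ is shown to be of order at most $(\log R)^{-1/2}$.

## 1. Introduction

We consider on $\mathbb R^2$ the Cauchy problem
$$\partial_tv=\tfrac12a(x/\varepsilon):\nabla^2v+\varepsilon^{-1}b(x/\varepsilon)\cdot\nabla v+f,\qquad v(0,\cdot)=u^0,\tag{1.1}$$
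with random coefficients, together with the diffusion
$$dX_t=\sqrt{a(X_t)}\,dW_t+b(X_t)\,dt.\tag{1.2}$$

Russo and Trutnau [19] solved equations of this type on the line, for a drift which is the derivative of a continuous process. White noise gives the Brox diffusion [10]. Their method relies on the scale function, which has no counterpart in higher dimension. The multidimensional theories of distributional drifts [11, 15] need more regularity than planar white noise has.

Planar white noise is in fact critical. If $b$ is its mollification at scale one, then $\varepsilon^{-1}b(\cdot/\varepsilon)$ has the law of its mollification at scale $\varepsilon$, with the same amplitude. Removing the mollifier in (1.1) and finding the large-scale behavior of (1.2) are therefore the same problem.

Let $\mathbb D$ be the symmetry group of the square. The pair $(a,b)$ has law $\mathbb P$ and locally Lipschitz realizations, and $a$ is symmetric. We make the following assumptions.

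- **(H1)** $\mathbb P$ is invariant under translations, and under $(a,b)\mapsto(O^Ta(O\cdot)O,\,O^Tb(O\cdot))$ for $O\in\mathbb D$.
- **(H2)** The restrictions of $(a,b)$ to two closed sets at distance at least $1$ are independent.
- **(H3)** $|a-I|\le\lambda$ and $\mathbb E\exp(\lambda^{-1}\sup_{B(0,1)}|b|)\le2$.

Almost surely $b$ grows at most logarithmically, so (1.2) is well posed. We write $P_x$ for the law of its solution from $x$, the coefficients being frozen.

**Theorem 1.1.** *There is $\lambda_0>0$ such that, under (H1)–(H3) with $\lambda\le\lambda_0$, the following holds for a deterministic $D\in[1/2,2]$ and almost every $(a,b)$. Whenever $\varepsilon\to0$ and $x_\varepsilon\to x$, the law of $(\varepsilon X_{t/\varepsilon^2})_{t\ge0}$ under $P_{x_\varepsilon/\varepsilon}$ converges weakly to that of $x+\sqrt D\,W$.*

The homogenization of (1.1) follows (Corollary 8.2). We also obtain a rate. Fix a radial probability density $q\in C^\infty(\mathbb R^2)$ which is positive in $B(0,1)$ and zero elsewhere, and put $q_r=r^{-2}q(\cdot/r)$. Let $\mathcal L=a:\nabla^2+2b\cdot\nabla$, which is twice the generator of (1.2).

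**Theorem 1.2.** *Under the same assumptions there is $C$ such that, for $R\ge2$,*
$$\Big\|\sup\big\{|u(0)-q_R*u(0)|:\ \mathcal Lu=0\text{ and }|u|\le1\text{ in }B(0,10R)\big\}\Big\|_{L^{60}(\mathbb P)}\le\frac C{\sqrt{\log R}}.$$

Luck [17], Derrida and Luck [13] and Fisher [14] predicted that two is the critical dimension, and that weak disorder is marginally irrelevant there. For $d\ge3$ the disorder decays like a power of the scale. In those dimensions diffusive behavior was proved by Bricmont and Kupiainen [9] for random walks, and by Sznitman and Zeitouni [21] for diffusions. Exit laws were studied in [6, 8]. To our knowledge the planar case was open, even for exit laws.

Earlier planar results use a structure which provides an invariant measure. This covers equations without drift [18], divergence-free drifts [1, 12] and gradient drifts [2, 7]. The last two groups of papers treat critical drifts and find anomalous behavior. No such structure is available here. Our result is perturbative, and we treat neither lattice walks nor the lower bound matching Theorem 1.2.

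Several ideas of the proof come from earlier work.

- The induction on scales, in which an isolated bad region is harmless at the next scale, goes back to [8, 9, 21].
- The leading term in Proposition 5.1 is the one-loop term of [14, 17].
- Measuring how far all local solutions are from being harmonic is customary in quantitative homogenization [3, 4].
- The arguments on circles in Section 6 are in the tradition of [5, 20].

What is new is the object being renormalized. We do not follow the transition kernel of the process. We follow a linear equation satisfied by all solutions of $\mathcal Lu=0$. This equation need not be Markovian, so it can be smoothed by substituting it into itself. The renormalization map is then a cubic polynomial, has no boundary layer, and preserves finite range of dependence. This makes the marginal term computable.

Section 2 fixes the notation. Section 3 constructs the coarse-grained equations, Section 4 estimates one step, and Section 5 closes the induction and proves Theorem 1.2. Sections 6 and 7 control hitting probabilities and traps. Section 8 proves Theorem 1.1 and returns to (1.1).

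## 2. Preliminaries

The letters $C,c$ denote absolute constants. We choose, in this order, a large power of two $L$, a small number $\alpha_0$, and $\lambda_0$. The constants in $C_L$ and $O_L(\cdot)$ may depend on $L$. We set $p=60$ and $\delta=L^{-8}$, and write $\|\cdot\|_s$ for the norm of $L^s(\mathbb P)$.

Solutions of $\mathcal Lu=0$ are called *$\mathcal L$-harmonic*. We use the maximum principle and the classical interior estimates [16]. *Level $n$* refers to the coefficients $a(L^n\cdot)$ and $L^nb(L^n\cdot)$, which satisfy (H1) and (H2). Quantities with index $n$ are measured in the corresponding units of space and time.

The *cell* $w\in\mathbb Z^2$ is $w+[-1,1]^2$. Two cells are *far* if $|w-w'|_\infty\ge20$, and *near* otherwise. We fix a continuous partition of unity $\chi_w=\chi(\cdot-w)\ge0$ subordinate to the cells, and write $\langle w\rangle=1+|w|$.

A random field is *local* if its value at $x$ is a fixed measurable function of the coefficients in $B(x,8)$, commuting with translations and with $\mathbb D$. The restrictions of a local field to pairwise far cells are independent.

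Let $\Phi=-\frac1{2\pi}\log|\cdot|$ and $\Gamma_r=\Phi-q_r*\Phi$. Then $\Gamma_r=\Gamma_1(\cdot/r)$ is radial, vanishes outside $B(0,r)$, and satisfies
$$-\Delta\Gamma_r=\delta_0-q_r,\qquad|\nabla^j\Gamma_r(x)|\le C|x|^{-j}\quad(j=1,2).\tag{2.1}$$
Convolution operators are denoted by their kernels. For a pair of functions $F=(F^0,F^1)$ and a distribution $\nu$, put
$$\mathsf DF=F^1-\Delta F^0,\qquad\Pi_r\nu=(\Gamma_r\nu,\ r^2q_r\nu).$$
Thus $\mathsf D\Pi_1\nu=\nu$ and $\Pi_r(-\Delta u)=(u-q_ru,\,-r^2\Delta q_ru)$. Moreover
$$\Pi_r\mathsf DF=\big(\Gamma_rF^1+F^0-q_rF^0,\ \ r^2q_rF^1-r^2\Delta q_rF^0\big).\tag{2.2}$$
For $r\ge1$ this is at most $Cr^2\sup_{\bar B(x,r)}|F|$ at $x$. If $r=L$ and $F$ is supported in a disc of radius $50$, it is at most $C\log L\,\sup|F|$.

For independent centered variables and fixed $s\ge2$ we use the Marcinkiewicz–Zygmund and Rosenthal inequalities
$$\Big\|\sum\xi_i\Big\|_s\le C\Big(\sum\|\xi_i\|_s^2\Big)^{1/2},\qquad\Big\|\sum\xi_i\Big\|_s\le C\Big(\sum\|\xi_i\|_2^2\Big)^{1/2}+C\Big(\sum\|\xi_i\|_s^s\Big)^{1/s}.\tag{2.3}$$
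We also use the von Bahr–Esseen inequality $\mathbb E|\sum\xi_i|^{3/2}\le2\sum\mathbb E|\xi_i|^{3/2}$. By splitting into residue classes, these extend to variables with a bounded range of dependence.

If $\xi_{w,w'}$ is bilinear in the restrictions of a centered local field to the cells $w$ and $w'$, then
$$\Big\|\sum_{w,w'\text{ far}}\xi_{w,w'}\Big\|_4\le C\Big(\sum\|\xi_{w,w'}\|_4^2\Big)^{1/2}.\tag{2.4}$$
To see this, restrict $w$ and $w'$ to two residue classes modulo $60$ and merge the cells which are near. The resulting groups are independent, and each term is centered given either of its two groups. Two applications of Burkholder's inequality give (2.4).

Let $\mathcal T_r$ be the set of smooth $\varphi$ supported in a disc of radius $r$, with $|\nabla^j\varphi|\le r^{-j}$ for $j\le2$.

**Lemma 2.1.** *Let $F$ be a random continuous pair, $\nu=\mathsf DF$ and $s\ge1$. Put $N_1=\sup_w\|\sup_{\text{cell }w}|F|\|_s$, and $N_r=\sup_{\varphi\in\mathcal T_r}\|\nu(\varphi)\|_s$ for $r=2,4,\dots,L$. Then*
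$$\Big\|\sup_{[-L,L]^2}|\Pi_L\nu|\Big\|_s\le C\sum_r(L/r)^{2/s}N_r,\qquad\big\|\operatorname{osc}_{B(w,10)}\Gamma_L\nu\big\|_s\le C\sum_rN_r/r.$$

*Proof.* Write $\Gamma_L=\Gamma_1+\sum_{r\ge2}k_r$, where $k_r=\Gamma_r-\Gamma_{r/2}$ is the dilation of a fixed test function. On a square of side $r$, the supremum of $|k_r\nu|$ is at most $C\sum_{j\le2}r^j$ times the average of $|\nabla^jk_r\nu|$. Its $L^s$ norm is therefore at most $CN_r$. The same holds for $r\nabla k_r\nu$, and for $L^2q_L\nu$ when $r=L$. The term $\Gamma_1\nu$ is bounded by (2.2). For the first estimate, cover $[-L,L]^2$ by $C(L/r)^2$ squares. For the second, use the bound on the gradient. ∎

## 3. Coarse-grained descriptions of the operator $\mathcal L$

A *kernel* is a continuous map $x\mapsto\beta(x,\cdot)\in L^1(\mathbb R^2)$ such that $\beta(x,\cdot)$ has integral zero and vanishes outside $B(x,8)$. It acts by $\beta u(x)=\int\beta(x,y)u(y)\,dy$.

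For a pair of kernels $\beta=(\beta^0,\beta^1)$, let $|\beta|(x)$ be the sum of the two $L^1$ norms. Put $[\beta]=\sup_{[-1,1]^2}|\beta|$ and $\mathfrak b=\mathsf D\beta$. Note that $|\beta u(x)|\le|\beta|(x)\operatorname{osc}_{B(x,8)}u$. Let $C_0=3(2+\|\Delta q\|_{L^1})$.

**Definition 3.1.** A *description* of $\mathcal L$ is a local random pair of kernels $\beta$ with the following properties.

- $|\beta|\le C_0$.
- $\mathbb E[\beta^1|\cdot|^2(0)]=0$.
- Every $u$ which is $\mathcal L$-harmonic in an open set $U$ satisfies, in the sense of distributions,
$$-\Delta u=\mathfrak bu\qquad\text{in }U_8=\{x:\bar B(x,8)\subset U\}.\tag{3.1}$$

Write $\bar\beta=\mathbb E\beta$ and $\tilde\beta=\beta-\bar\beta$. The mean $\bar\beta$ is a pair of convolution operators invariant under $\mathbb D$. Its odd moments vanish and its second moments are isotropic. By the second property, $\bar\beta^1$ annihilates the polynomials of degree at most three, and so does $\bar{\mathfrak b}$.

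Let $Y_w$ and $\tilde Y_w$ be the suprema of $|\beta|$ and $|\tilde\beta|$ on the cell $w$. Besides $|\bar\beta|$, three numbers measure a description.

- Its *size* is $y=\|Y_0\|_p$.
- Its *drift* $d=\beta^1\mathrm{id}$ is a centered stationary vector field. By symmetry, $\int\mathbb E[d(0)\otimes d(x)]\,dx=gI$ for a number $g\in[0,Cy^2]$.
- Its *third moment* is $\kappa=\sup|\mathbb E\,\mathsf T(\tilde\beta,\tilde\beta,\tilde\beta)|$. The supremum is over trilinear forms of norm at most one on the separable Banach space of pairs of kernels restricted to $x\in[-50,50]^2$, normed by $\sup|\beta|$.

We now construct a description at each level.

**Exact kernels.** Let $r\in\{1,L\}$. Let $P_z\phi$ be the $\mathcal L$-harmonic function in $B(z,5r)$ with boundary values $\phi$. For $|x-z|\le r$, set
$$\beta^z\phi(x)=\Pi_r(-\Delta P_z\phi)(x).$$
This is a pair of measures of mass zero, with $|\beta^z|\le C_0/3$. If $u$ is $\mathcal L$-harmonic near the closed disc, then $\beta^zu=\Pi_r(-\Delta u)$. These measures are continuous in $x$ for the total variation norm, and absolutely continuous with respect to arc length. They therefore acquire densities when integrated in $z$.

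**Normalization.** Suppose that $\beta^\circ$ is local, $|\beta^\circ|\le C_0/3$, and $\Pi_1(-\Delta u)=\beta^\circ u$ in $U_8$ for all $\mathcal L$-harmonic $u$. Then $\beta^{\circ1}+\Delta q$ annihilates these functions. Put
$$m=\mathbb E[\beta^{\circ1}|\cdot|^2(0)],\qquad s=-\frac m{4+m},\qquad\beta'=\big(\beta^{\circ0},\ (1+s)\beta^{\circ1}+s\Delta q\big).\tag{3.2}$$
If $|m|\le1$, then $\beta'$ is a description, because $\mathsf D\Pi_1$ is the identity and $(1+s)m+4s=0$.

**Level zero.** Take $r=1$ and $\beta^\circ(x,\cdot)=\int q(x-z)\beta^z(x,\cdot)\,dz$, and normalize. An $\mathcal L$-harmonic function satisfies $-\Delta u=(a-I):\nabla^2u+2b\cdot\nabla u$. The interior $W^{2,2}$ estimate then gives $|\beta^z|\le C(\lambda+\sup_{B(z,5)}|b|)$; this bound is trivial when the supremum exceeds one. We obtain a description $\beta_0$ with $y\le C\lambda$.

**One step.** Let $\beta$ be a description and put $T=\Gamma_L\mathfrak b$. Applying $\Gamma_L$ to (3.1) gives $u=q_Lu+Tu$. Substituting this identity into itself gives $u=(q_L+Tq_L+T^2)u$. Inserting the result into the right side of (3.1), we find $\Pi_L(-\Delta u)=\hat\beta u$, where
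$$\hat\beta=\hat\beta_1+\hat\beta_2+\hat\beta_3=\Pi_L\mathfrak bq_L+\Pi_L\mathfrak bTq_L+\Pi_L\mathfrak bT^2.\tag{3.3}$$
At the point $x$, all this involves only $B(x,4L)$.

Let $G_z$ be the event that $|\beta|\le\delta$ on $\bar B(z,6L)$. With $r=L$ in the exact kernels, define
$$\beta^\circ(x,\cdot)=\int q_L(x-z)\big[\mathbf 1_{G_z}\hat\beta(x,\cdot)+\mathbf 1_{G_z^c}\beta^z(x,\cdot)\big]\,dz.\tag{3.4}$$
This depends only on the coefficients in $B(x,8L)$. On $G_z$ we have $|\hat\beta|\le CL^2\delta\le1$. We rescale space by $L$, which leaves $|\beta^\circ|$ unchanged, and apply (3.2). The result is a description $\beta'$ at the next level. Its parameters are denoted by primes. The notation $[\cdot]$ for $\beta^\circ$ and $\hat\beta_j$ refers to the rescaled kernels.

Let $Y^*$ be the maximum of $Y_w$ over $|w|\le10L$, attained at $w^*$. Let $Y^{**}$ be the maximum over those of these cells which are far from $w^*$. By independence,
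$$\|Y^*\|_p\le CL^{2/p}y,\qquad\|Y^*Y^{**}\|_p\le C_Ly^2.\tag{3.5}$$
The next lemma shows that a single defect, however strong, is weakened by one step.

**Lemma 3.2.** *If $|z|\le3L$ and $|x-z|\le L$, then $|\beta^z|(x)\le CL^{-1}\log L\;Y^*+CL^3Y^{**}$.*

*Proof.* Let $u$ be $\mathcal L$-harmonic in $B(z,5L)$, with $|u|\le1$. On $B(z,4L)$ write $\beta u=F+F'$, where $F=\mathbf 1_{B(w^*,40)}\beta u$. Then $|F'|\le Y^{**}$, and
$$\Pi_L(-\Delta u)=\Pi_L\mathsf DF+O(L^2Y^{**}).$$
If $|w^*-z|>2L+40$, the first term vanishes at $x$ and we are done.

Otherwise let $\omega=\operatorname{osc}_{B(w^*,48)}u$, so that $|F|\le Y^*\omega\le C_0\omega$. On a circle $\partial B(w^*,r)$ with $100\le r\le L/2$,
$$u=q_Lu+\Gamma_LF^1-q_LF^0+O(L^2Y^{**}).$$
The oscillation of $q_Lu$ on this circle is at most $Cr/L$. Since $\Gamma_L$ is radial, (2.1) bounds the oscillation of $\Gamma_LF^1$ by $C\omega/r$. Also $|q_LF^0|\le C\omega/L^2$. The maximum principle gives
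$$\omega\le Cr/L+C\omega/r+CL^2Y^{**}.$$
Taking for $r$ a large absolute constant, we get $\omega\le C/L+CL^2Y^{**}$. Finally, $|\Pi_L\mathsf DF|\le C\log L\,Y^*\omega$ by (2.2). ∎

We have $[\hat\beta_j]\le(CL^2Y^*)^j$. On $G_z$, the terms $\hat\beta_2$ and $\hat\beta_3$ are at most $CL^4\delta Y^*$. Off $G_z$ we have $Y^*>\delta$, so $Y^{**}\le\delta^{-1}Y^*Y^{**}$. Lemma 3.2 and (3.5) therefore give
$$\|[\beta^\circ]\|_p\le\|[\hat\beta_1]\|_p+CL^{-1/2}y+C_Ly^2.\tag{3.6}$$
Since $\mathbb P(Y^*>\delta)\le C_Ly^{60}$ and all the kernels are bounded by $C_L$, we also have
$$\|[\hat\beta_j]\|_4\le C_Ly^j,\qquad\|[\beta^\circ-\hat\beta]\|_4\le C_Ly^{15}.\tag{3.7}$$

## 4. Moment estimates for one step

The constants which do not depend on $L$ matter in this section. Let $\mathsf{Lin}\,\beta$ denote $\Pi_L\mathfrak bq_L$, rescaled. Put
$$\beta_w=\chi_w\tilde\beta,\qquad\mathfrak b_w=\mathsf D\beta_w,\qquad T_w=\Gamma_L\mathfrak b_w,\qquad\tilde T=\sum_wT_w.$$
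Since $\beta_w$ annihilates constants, (2.1) and (2.2) give
$$|\beta_wT_{w'}\phi|\le C\,\tilde Y_w\tilde Y_{w'}\,\langle w-w'\rangle^{-1}\operatorname{osc}_{B(w',10)}\phi.\tag{4.1}$$
The left side vanishes if $|w-w'|>2L$.

**Lemma 4.1.** *The following estimates hold.*

1. $|\mathsf{Lin}\,\bar\beta|\le CL^{-2}|\bar\beta|$.
2. $\|[\mathsf{Lin}\,\tilde\beta]\|_p\le C(\sqrt g+L^{-1/4}y)$.
3. *The third moment of $\mathsf{Lin}\,\tilde\beta$ is at most $CL^{-1}(\log L)^3\kappa$.*

*Proof.* 1. The operator $\bar{\mathfrak b}$ annihilates cubic polynomials. Taylor's formula gives $\|\bar{\mathfrak b}q_L\|_{L^1}\le CL^{-4}|\bar\beta|$, and both kernels of $\Pi_L$ have $L^1$ norm at most $CL^2$.

2. The density of $\Pi_L\tilde{\mathfrak b}q_L$ at $(x,v)$ is $\Pi_L\tilde{\mathfrak b}[q_L(\cdot-v)](x)$. Here $v$ ranges over a disc of radius $CL$, and $q_L(\cdot-v)\in CL^{-2}\mathcal T_L$. By Minkowski's inequality it suffices to bound $\sup|\Pi_L\tilde{\mathfrak b}\phi|$ uniformly in $\phi\in\mathcal T_L$. We apply Lemma 2.1 to $F=\tilde\beta\phi$ with $s=p$, and claim that
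$$N_r\le C(r/L)(\sqrt g+r^{-1/4}y).\tag{4.2}$$
Summation over $r$ then proves the assertion.

For bounded $r$, (4.2) follows from $|F|\le C\tilde Y_w/L$ on the cell $w$. For larger $r$, let $\varphi\in\mathcal T_r$. We have $\tilde\beta^1\phi=d\cdot\nabla\phi+O(\tilde Y_w/L^2)$, with a centered remainder. By (2.3), this remainder and the term $\int\Delta\varphi\,\tilde\beta^0\phi$ contribute at most $Cy/L$.

It remains to bound $\int\psi\cdot d$, where $\psi=\varphi\nabla\phi$ satisfies $|\psi|\le1/L$ and $|\nabla\psi|\le C/(rL)$. Cut its support into squares of side $\ell=\sqrt r$. The integral over one square has $L^p$ norm at most $C\ell y/L$, by (2.3). Its variance is at most $C(g\ell^2+y^2\ell)/L^2$, by the definition of $g$; the second term accounts for the boundary of the square and for the variation of $\psi$. The squares form four independent families. Rosenthal's inequality now gives the bound
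$$C\,\frac r\ell\,\frac{\ell\sqrt g+\sqrt\ell\,y}L+C\Big(\frac r\ell\Big)^{2/p}\frac{\ell y}L,$$
which implies (4.2).

3. Write $\mathsf{Lin}\,\tilde\beta=\sum_w\mathsf{Lin}\,\beta_w$. At most $CL^2$ cells matter. By (2.2), each map $\tilde\beta\mapsto\mathsf{Lin}\,\beta_w$ has norm at most $CL^{-1}\log L$. Expand a trilinear form accordingly. A term has mean zero if one of its three cells is far from both others. Each of the $CL^2$ remaining terms has mean at most $C(L^{-1}\log L)^3\kappa$, by stationarity. ∎

**Lemma 4.2.** $\|[\hat\beta_2-\mathbb E\hat\beta_2]\|_4\le Cy^2\sqrt{\log L}+C_Ly|\bar\beta|$.

*Proof.* Replacing $\beta$ by $\tilde\beta$ costs $C_Ly|\bar\beta|$. As before, it is enough to apply Lemma 2.1, with $s=4$, to $F=\tilde\beta\tilde T\phi-\mathbb E[\tilde\beta\tilde T\phi]$ for $\phi\in\mathcal T_L$.

The second estimate of Lemma 2.1 and (4.2) give $\|\operatorname{osc}_{B(w,10)}\tilde T\phi\|_8\le Cy\log L/L$. Hence $N_1\le Cy^2\log L/L$.

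For $\varphi\in\mathcal T_r$, write $(\tilde{\mathfrak b}\tilde T\phi)(\varphi)=\sum\xi_{w,w'}$ with $\xi_{w,w'}=(\mathfrak b_wT_{w'}\phi)(\varphi)$. There are $Cr^2$ relevant cells $w$, and (4.1) gives $\|\xi_{w,w'}\|_4\le Cy^2L^{-1}\langle w-w'\rangle^{-1}$. Use (2.4) for the far pairs, and (2.3) for the near pairs after centering. This yields $N_r\le Cy^2(r/L)\sqrt{\log L}$. Summing over $r$ concludes the proof. ∎

**Lemma 4.3.** *In the step from $\beta$ to $\beta'$, the number $m$ in (3.2) equals $\Psi(\tilde\beta)+O_L(y^3)$, where*
$$\Psi(\tilde\beta)=\mathbb E[\tilde{\mathfrak b}\Gamma_L\tilde{\mathfrak b}]\,|\cdot|^2=\mathbb E\big[\tilde\beta^1\tilde T|\cdot|^2(0)\big],\qquad|\Psi(\tilde\beta)|\le Cy^2.$$

*Proof.* The mean of each operator considered here is a $\mathbb D$-invariant convolution annihilating constants. It therefore maps $|\cdot|^2$ to a constant. This proves that the two expressions for $\Psi$ agree.

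By (3.3) and (3.7), $m=\mathbb E[\mathfrak b+\mathfrak bT]\,|\cdot|^2+O_L(y^3)$. Since $\bar{\mathfrak b}|\cdot|^2=0$, this is $\Psi(\tilde\beta)+O_L(y^3)$. In the second expression for $\Psi$, only the terms $T_{w'}$ with $|w'|\le C$ contribute, by independence. They are bounded by (4.1). ∎

## 5. Decay of the effective noise

The linearized step preserves $g$. The sign of the next term decides the problem.

**Proposition 5.1.** *If $y$ is small enough, depending on $L$, then*
$$g'=g-\frac{\log L}{4\pi}\,g^2+O(y^4+\kappa)+O_L(y^5+y^3|\bar\beta|).$$

*Proof.* For stationary vector fields with finite range of dependence, put
$$(\xi,\xi')=\int\sum_i\operatorname{Cov}(\xi_i(0),\xi_i'(x))\,dx.$$
Then $(d,d)=2g$. For a compactly supported $k$ we have $(k*\xi,\xi')=(\int k)\,(\xi,\xi')$.

In the old units, the drift of the rescaled $\hat\beta$ is $Lq_L\,\mathfrak b(1+T+T^2)\,\mathrm{id}$. The factor $L$ is compensated by the change of variable in $(\cdot,\cdot)$. The convolution $q_L$ and the term $\Delta\beta^0$ drop out. Put $d_2=\beta^1T\,\mathrm{id}$ and $d_3=\beta^1T^2\mathrm{id}$. By (3.2) and (3.7),
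$$\frac{2g'}{(1+s)^2}=2g+2(d,d_2)+(d_2,d_2)+2(d,d_3)+O_L(y^5).\tag{5.1}$$
By Lemma 4.3, the factor $(1+s)^2$ produces only admissible errors.

We may replace $\beta$ by $\tilde\beta$ throughout. This does not change $(d,d_2)$, because $\bar\beta\,\mathrm{id}=0$ and $\int\bar\beta^1=0$. It changes the last two terms by $O_L(y^3|\bar\beta|)$.

Decompose into cells by setting
$$\mathsf d_w=\int\beta^1_w\,\mathrm{id},\qquad\mathsf d_{w,w'}=\int\beta_w^1T_{w'}\mathrm{id},\qquad\mathsf d_{w,w',w''}=\int\beta_w^1T_{w'}T_{w''}\mathrm{id}.$$
Then $\sum_{w}\mathbb E[\mathsf d_0\otimes\mathsf d_w]=gI$.

In $(d,d_2)=\sum_{w,w'}\mathbb E[\mathsf d_0\cdot\mathsf d_{w,w'}]$, a term vanishes if one cell is far from both others. The remaining terms form a trilinear form of norm at most $C$, by (4.1). Hence $|(d,d_2)|\le C\kappa$.

Let $\mathsf K_w=\nabla\Gamma_L(w)$ for $w\ne0$, and $\mathsf K_0=0$. This sequence is odd, and
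$$I_L:=\sum_w|\mathsf K_w|^2=\frac{\log L}{2\pi}+O(1).$$
Taylor's formula, (2.1) and (2.2) give, with $e=w-w'$ and $e'=w'-w''$,
$$\begin{aligned}\mathsf d_{w,w'}&=(\mathsf d_w\cdot\mathsf K_e)\,\mathsf d_{w'}+O\big(\tilde Y_w\tilde Y_{w'}\langle e\rangle^{-2}\big),\\ \mathsf d_{w,w',w''}&=(\mathsf d_w\cdot\mathsf K_e)(\mathsf d_{w'}\cdot\mathsf K_{e'})\,\mathsf d_{w''}+O\big(\tilde Y_w\tilde Y_{w'}\tilde Y_{w''}(\langle e\rangle^{-2}\langle e'\rangle^{-1}+\langle e\rangle^{-1}\langle e'\rangle^{-2})\big).\end{aligned}\tag{5.2}$$
These estimates are deterministic. They remain valid if the factors come from different copies of $\tilde\beta$.

The mean of a four-linear expression in $\beta_{w_1},\dots,\beta_{w_4}$ is the sum of three *pairings* and a remainder. In a pairing, two of the four slots are filled with an independent copy of $\tilde\beta$. The remainder is the fourth cumulant, and it vanishes unless the four cells are connected by the nearness relation. By (4.1), the remainders contribute $O(y^4)$ to (5.1).

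*The term $(d_2,d_2)=\sum_{w,v,v'}\operatorname{Cov}(\mathsf d_{0,w},\mathsf d_{v,v'})$.* The pairing internal to the two factors is removed by the covariance. In the other two pairings, $(v,v')$ must be near $(0,w)$, respectively near $(w,0)$. Apply (5.2), and replace $\mathsf K_{v-v'}$ by $\mathsf K_{-w}$, respectively by $-\mathsf K_{-w}$. The errors add up to at most $Cy^4\sum_w\langle w\rangle^{-3}=O(y^4)$. The first pairing gives $g|\mathsf K_w|^2\cdot2g$, and the second gives $-g^2|\mathsf K_w|^2$. Thus
$$(d_2,d_2)=g^2I_L+O(y^4).$$

*The term $(d,d_3)=\sum\mathbb E[\mathsf d_0\cdot\mathsf d_{w,w',w''}]$.* There are three pairings.

- If $w$ is paired with $w'$, the sum contains $\mathbb E[\tilde\beta^1\tilde T]$. This is a convolution of integral zero, so the contribution vanishes.
- If $w'$ is paired with $w''$, the sum contains $\mathbb E[\tilde T\tilde T\,\mathrm{id}]$. This is a constant, which $\tilde\beta^1$ annihilates.
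- If $w$ is paired with $w''$, then $w''$ is near $w$ and $w'$ is near $0$. Apply (5.2), and replace $\mathsf K_e$ by $\mathsf K_w$ and $\mathsf K_{e'}$ by $-\mathsf K_w$. The contribution is $-g^2I_L+O(y^4)$.

Therefore the right side of (5.1) is $2g-g^2I_L$, up to the stated errors. ∎

Consider the condition
$$\mathbf I(\alpha):\qquad g\le\alpha^2,\qquad y\le A\alpha,\qquad\kappa\le(\log L)^{3/4}\alpha^4,\qquad|\bar\beta|\le\alpha^{3/2}.$$

**Proposition 5.2.** *There is an absolute constant $A$ with the following property. If $L$ is large and $\alpha$ is small depending on $L$, then $\mathbf I(\alpha)$ for $\beta$ implies $\mathbf I(\alpha')$ for $\beta'$, where $\alpha'^2=\alpha^2-\alpha^4$.*

*Proof.* Lemma 4.3 gives $|s|\le C_L\alpha^2$. By (3.6) and Lemma 4.1,
$$y'\le C_1(1+L^{-1/4}A)\,\alpha+C_L\alpha^{3/2},$$
with $C_1$ absolute. Take $A=4C_1+4$ and $L\ge A^4$. Then $y'\le A\alpha'$.

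By Lemma 4.1 and (3.7), $|\bar\beta'|\le CL^{-2}\alpha^{3/2}+C_L\alpha^2\le\alpha'^{3/2}$.

By Lemma 4.2 and (3.7),
$$\tilde\beta'=\mathsf{Lin}\,\tilde\beta+\mathcal E,\qquad\|[\mathcal E]\|_4\le C\sqrt{\log L}\,\alpha^2+C_L\alpha^{5/2}.\tag{5.3}$$
Since $\|[\mathsf{Lin}\,\tilde\beta]\|_4\le C\alpha$, Hölder's inequality and Lemma 4.1 give
$$\kappa'\le\tfrac14\kappa+C\sqrt{\log L}\,\alpha^4+C_L\alpha^{9/2}\le(\log L)^{3/4}\alpha'^4.$$

Finally, $g\mapsto g-\frac{\log L}{4\pi}g^2$ is increasing on $[0,\alpha^2]$. Proposition 5.1 therefore gives
$$g'\le\alpha^2-\Big(\frac{\log L}{4\pi}-C(\log L)^{3/4}\Big)\alpha^4+C_L\alpha^{9/2}\le\alpha^2-\alpha^4.\qquad∎$$

For $\lambda$ small depending on $\alpha_0$, the description $\beta_0$ satisfies $\mathbf I(\alpha_0)$. We thus obtain descriptions $\beta_n$ at all levels, with
$$\|[\beta_n]\|_p\le A\alpha_n,\qquad\alpha_0^{-2}+n\le\alpha_n^{-2}\le\alpha_0^{-2}+2n.\tag{5.4}$$

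*Proof of Theorem 1.2.* Write $R=rL^n$ with $1\le r<L$. At level $n$, equation (3.1) gives $u(0)-q_ru(0)=\Gamma_r\mathfrak b_nu(0)$. By (2.2), this is at most $CL^2\sup_{\bar B(0,L)}|\beta_n|$. Now apply (5.4). ∎

Let $s_n$ be the number $s$ used in passing from level $n$ to level $n+1$. It will be the correction to the time scale. The bound $|s_n|\le C\alpha_n^2$ is not summable, but it can be improved.

**Lemma 5.3.** *The sum $\sum_n|s_n|$ is finite, and tends to zero with $\alpha_0$.*

*Proof.* Let $1\le N\le n$ and $k=n-N$. Iterating (5.3) gives
$$\|[\tilde\beta_n-\mathsf{Lin}^N\tilde\beta_k]\|_4\le C_L^N\alpha_k^2.$$
Since $\Psi$ is quadratic, $|\Psi(\tilde\beta_n)-\Psi(\mathsf{Lin}^N\tilde\beta_k)|\le C_L^N\alpha_k^3$.

In the units of level $k$, the operator $\mathsf D\,\mathsf{Lin}^N\tilde\beta_k$ equals $\tilde{\mathfrak b}_k\,q_Lq_{L^2}\cdots q_{L^N}$. The first expression for $\Psi$ is invariant under rescaling. Hence
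$$\Psi(\mathsf{Lin}^N\tilde\beta_k)=\mathbb E\big[\tilde\beta_k^1\,h\,\tilde{\mathfrak b}_k|\cdot|^2(0)\big],\qquad h=q_L*\dots*q_{L^N}*\Gamma_{L^{N+1}}.$$
As in Lemma 4.3, only cells within bounded distance of the origin contribute. The function $h$ is radial, so $\nabla h(0)=0$, and $|\nabla^2h|\le C_LL^{-2N}$. The expectation is therefore $O_L(L^{-2N}\alpha_k^2)$.

Choose $N=\lfloor c_L\log(1/\alpha_n)\rfloor$, with $c_L>0$ so small that $C_L^N\le\alpha_n^{-1/2}$. If $N\le n$, then $\alpha_k\le2\alpha_n$. Lemma 4.3 then gives $|s_n|\le C_L\alpha_n^{2+\gamma}$ for some $\gamma=\gamma(L)>0$. At most $C_L\log(1/\alpha_0)$ indices have $n<N$, and for those $|s_n|\le C\alpha_0^2$. The conclusion follows from (5.4). ∎

## 6. Harnack inequality and hitting probabilities

Let $H_n(z)$ be the supremum of $\operatorname{osc}_{\bar B(z,1)}\log u$ over all positive $\mathcal L$-harmonic functions in $B(z,20)$, at level $n$. Define $H_n^+(z)$ in the same way, with $\bar B(z,14)$ in place of $\bar B(z,1)$.

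If a compact connected set is covered by closed unit discs, then the oscillation of $\log u$ on it is at most the sum of the oscillations on these discs.

**Proposition 6.1.** *There is an absolute constant $H_*$ such that, for every $n$ and every finite $\Lambda\subset\mathbb Z^2$,*
$$\mathbb P(H_n(z)>H_*)\le C_L\alpha_n^{30},\qquad\mathbb E\exp\Big(24\sum_{w\in\Lambda}H_n(w)\Big)\le C^{|\Lambda|}.\tag{6.1}$$

*Proof.* Let $u$ be positive and $\mathcal L$-harmonic in $B(z,20)$. For $x\in\bar B(z,4)$, equation (3.1) gives
$$|u(x)-qu(x)|\le\eta\,u(x),\qquad\eta=Ce^{H_n^+(z)}\sup_{\bar B(z,5)}|\beta_n|.$$
Suppose $\eta\le1/2$, and let $x,x'\in\bar B(z,1)$. Then $u(x)\le2qu(x)\le C\int_{B(x,1)}u$. Also $u(x')\ge(2/3)^4q^{*4}u(x')\ge c\int_{B(x,1)}u$. So $H_n(z)\le H_*$ for an absolute constant $H_*$.

Put $Q=24\cdot41^2$. We prove by induction that $\mathbb Ee^{2QH_n^+}\le C_L$ and $\mathbb Ee^{QH_n}\le e^{QH_*}+1$.

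The first bound, together with (5.4), gives $\mathbb P(\eta>1/2)\le C\,\mathbb E\eta^{30}\le C_L\alpha_n^{30}$. Since $H_n\le H_n^+$, the second bound follows by Cauchy–Schwarz when $\alpha_0$ is small. The variables $H_n(w)$ are independent within each residue class modulo $41$. Hölder's inequality then gives (6.1) at level $n$.

To pass to level $n+1$, consider the circles of radii $15L+3i$, for $0\le i<L$, in the units of level $n$. By the maximum principle, $H^+_{n+1}(0)$ is at most the sum of $H_n(w)$ over the lattice points within distance $1$ of any one of these circles. Averaging over $i$ gives
$$H_{n+1}^+(0)\le L^{-1}\sum_{|w|\le19L}H_n(w).$$
For $L\ge Q$, (6.1) now yields $\mathbb Ee^{2QH^+_{n+1}}\le C_L$, with a constant independent of $n$.

At level zero, chain the classical Harnack inequality along discs of radius $(1+\sup|b|)^{-1}$. This gives $H_0^+(z)\le C(1+\sup_{B(z,20)}|b|)$, and (H3) starts the induction. ∎

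**Lemma 6.2.** *Let $U$ be a bounded open set containing $\bar B(z,25)$. Let $\gamma$ be a compact connected set containing $x$ and $\partial B(z,25)$, whose $22$-neighborhood lies in $U\setminus\bar B(z,1)$. Then, at level $n$,*
$$P_x\big(\text{hit }\bar B(z,25)\text{ before leaving }U\big)\ge\exp\Big(-\sum_{w\in\mathbb Z^2,\ \operatorname{dist}(w,\gamma)\le1}H_n(w)\Big).$$

*Proof.* We may assume $x\notin\bar B(z,25)$. Let $u$ be the probability of hitting $\bar B(z,1)$ before leaving $U$. It is positive and $\mathcal L$-harmonic in the neighborhood of $\gamma$. By the strong Markov property, the left side is at least $u(x)/\max_{\partial B(z,25)}u$. Chaining along $\gamma$ bounds this ratio from below. ∎

**Corollary 6.3.** *There is an absolute $c_0>0$ with the following property. Let $x$ lie in a disc $V$, within distance $10$ of its boundary. If $H_n\le H_*$ on $\mathbb Z^2\cap B(x,100)$, then the process from $x$ leaves $V$ before leaving $B(x,100)$ with probability at least $c_0$.*

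*Proof.* Take $z$ on the outward normal, at distance $40$ from $x$. Apply Lemma 6.2 with $U=B(x,100)$ and with $\gamma$ the union of $\partial B(z,25)$ and the segment joining it to $x$. ∎

## 7. About traps and exit times

Let $K=300$. At level $n$, define
$$Z_n(w)=\sup_xE_x\big[\text{time spent in }B(w,1)\text{ before leaving }B(w,K)\big],$$
$$\mathcal R_n(w)^{-1}=\min_{|x-w|=K}P_x\big(\text{leave }B(w,2KL)\text{ before hitting }\bar B(w,2)\big).$$
The mean exit time from a disc of radius at most $100$ is bounded by a sum of at most $C$ variables $Z_n(w)$. An exponential barrier gives $Z_0(w)\le C\exp(C\sup_{B(w,K)}|b|)$.

Counting the returns to $\bar B(w,2)$ after exits from $B(w,K)$, we find
$$Z_{n+1}(z)\le L^{-2}\sum_{|w-Lz|\le L+1}\mathcal R_n(w)Z_n(w).\tag{7.1}$$

Let $\mathcal G_n$ be the event that $|\beta_n|\le\delta$ on $B(0,3KL)$ and $H_n\le H_*$ at all lattice points of this disc. Then $\mathbb P(\mathcal G_n^c)\le C_L\alpha_n^{30}$.

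**Lemma 7.1.** $\|\max_{|w|\le2L}\mathcal R_n(w)\|_{12}\le C\log L$.

*Proof.* Let $u(x)$ be the probability appearing in the definition of $\mathcal R_n(w)$. Work first on $\mathcal G_n$. By (3.1), the function $v=u-\beta_n^0u$ satisfies $|\Delta v|\le\delta$ in the annulus $11\le|x-w|\le2KL-9$. On the inner circle $v\ge-\delta$. On the outer circle $v\ge c_0-\delta$, by Corollary 6.3. Comparison with the logarithm gives
$$u\ge c/\log L-CL^2\delta\qquad\text{on }|x-w|=K.$$
Hence $\mathcal R_n(w)\le C\log L$ on $\mathcal G_n$.

In general, apply Lemma 6.2 with $U=B(w,3KL)\setminus\bar B(w,2)$ and $|z-w|=2KL+30$. Take for $\gamma$ the circles $\partial B(w,K)$ and $\partial B(z,25)$ joined by a segment. By (6.1), $\|\mathcal R_n(w)\|_{24}\le C_L$. The event $\mathcal G_n^c$ therefore contributes at most $C_L\alpha_n$. ∎

The two factors in (7.1) are correlated, so a direct iteration would lose integrability. The next lemma avoids this loss.

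**Lemma 7.2.** *If $M\ge1$ and $\mathbb EZ_k\le M$ for all $k\le n$, then $\|Z_k\|_2\le CM\log L$ for all $k\le n+1$.*

*Proof.* Split the sum in (7.1) into residue classes modulo $2K+1$, within which the $Z_k(w)$ are independent. Remove the largest $Z_k(w)$ from each class. The sum of the others is at most $(\sum_{w\ne w'}Z_k(w)Z_k(w'))^{1/2}$. Thus
$$Z_{k+1}(z)\le CL^{-2}\max_w\mathcal R_k(w)Z_k(w)+U_k(z)\max_w\mathcal R_k(w),\tag{7.2}$$
where $U_k(z)$ is $L^{-2}$ times the sum of these square roots over the classes. Expanding the square and using independence,
$$\mathbb E\Big(\sum_{w\ne w'}Z_k(w)Z_k(w')\Big)^2\le C\big(L^8M^4+L^6M^2\|Z_k\|_2^2+L^4\|Z_k\|_2^4\big).$$
So $\|U_k\|_4\le C(M+L^{-1}\|Z_k\|_2)$.

Iterate the first term of (7.2). After $j$ iterations we get a maximum over at most $(CL^2)^j$ chains of cells $(w_i)$ with $|w_i-Lw_{i+1}|\le L+1$.

In the original units, $\mathcal R_i(w_i)$ depends on the annulus with center $L^iw_i$ and radii $2L^i$ and $2KL^{i+1}$. Along a chain, the annuli of index at most $i-2$ lie in $B(L^iw_i,\frac32L^i)$. Hence the factors of even index are independent, and so are those of odd index.

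Apply Hölder's inequality with exponents $12,12,12,4$ to the even factors, the odd factors, the last maximum of $\mathcal R$, and $U$. Taking the maximum over chains costs $(CL)^j$ in $L^2$. With $\rho=CL^{-1}\log L$, Lemma 7.1 gives
$$\|Z_k\|_2\le C\log L\sum_{j<k}\rho^j\big(M+L^{-1}\|Z_{k-1-j}\|_2\big)+\rho^k\|Z_0\|_4.$$
For large $L$, the assertion follows by induction on $k$. ∎

We can now add a constant source to the coarse-grained equations.

**Proposition 7.3.** *There are an absolute constant $M$, numbers $\tau_n\to\tau_\infty\in[1/2,2]$, and centered local continuous pairs $\theta_n$ with the following properties. If $-\mathcal Lu=\mu$ in $U$ at level $n$, with $\mu$ constant, then*
$$-\Delta u=\mu\tau_n+\mathfrak b_nu+\mu\,\mathsf D\theta_n\qquad\text{in }U_8.\tag{7.3}$$
*Moreover, with $[\theta]=\sup_{[-1,1]^2}|\theta|$,*
$$\|[\theta_n]\|_{3/2}\le\alpha_n^5,\qquad\|(Z_n-M)_+\|_{3/2}\le\alpha_n^4.\tag{7.4}$$

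*Proof.* *Construction.* Let $e_z$ be the mean exit time from $B(z,5r)$. Then $u=P_zu+\frac\mu2e_z$ in this disc. For any number $\tau$ it follows that
$$\Pi_r(-\Delta u-\mu\tau)=\beta^zu+\mu r^2\theta^z,\qquad\theta^z=r^{-2}\Pi_r\big(-\tfrac12\Delta e_z-\tau\big).$$
At level zero we take $r=\tau=1$ and $\theta^\circ(x)=\int q(x-z)\theta^z(x)\,dz$.

Given (7.3), we take $r=L$ and $\tau=\tau_n$. The substitution which led to (3.3) now gives
$$\Pi_L(-\Delta u-\mu\tau_n)=\hat\beta u+\mu L^2\hat\theta,\qquad\hat\theta=L^{-2}\Pi_L\big(\mathsf D\theta_n+\mathfrak b_n(1+T)\Gamma_L\mathsf D\theta_n\big).$$
Here we used that $\mathfrak b_n$ annihilates constants. Define $\theta^\circ$ from $\hat\theta$ and $\theta^z$ by formula (3.4), with the same events $G_z$, and rescale.

In both cases we obtain $\Pi_1(-\Delta u-\mu\tau)=\beta^\circ u+\mu\theta^\circ$. Multiply the second component by $1+s$, as in (3.2). This gives (7.3) at the new level, with
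$$\tau'=(1+s)(\tau+\mathbb E\theta^{\circ1}),\qquad\theta'=\big(\theta^{\circ0}-\mathbb E\theta^{\circ0},\ (1+s)(\theta^{\circ1}-\mathbb E\theta^{\circ1})\big).\tag{7.5}$$

*Level zero.* The interior estimate gives $|\theta^z|\le C(\lambda+\sup|b|)e^{C\sup|b|}$, the suprema being over $B(z,5)$. So (7.4) holds and $|\tau_0-1|\le\alpha_0$, provided $M$ is large and $\lambda$ is small.

*Induction.* Assume (7.4) and $\tau_k\in[1/2,2]$ up to level $n$. Lemma 7.2 gives $\|Z_{n+1}\|_2\le C_L$. We bound the three contributions to $\|[\theta^\circ]\|_{3/2}$.

- For $\nu=\mathsf D\theta_n$, the von Bahr–Esseen inequality gives $N_r\le Cr^{4/3}\alpha_n^5$ in Lemma 2.1. The first term of $\hat\theta$ thus contributes at most $CL^{-2/3}\log L\,\alpha_n^5$.
- On $G_z$, the rest of $\hat\theta$ is at most $CL^2\delta\sup_{B(0,10L)}|\theta_n|$. It contributes at most $CL^{10/3}\delta\,\alpha_n^5$.
- The pair $\theta^z$ is bounded by $C$ times $1$ plus a sum of at most $C$ variables $Z_{n+1}$. By Hölder's inequality it contributes at most $C_L\mathbb P(Y^*>\delta)^{1/6}\le C_L\alpha_n^{10}$.

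Hence $\|[\theta^\circ]\|_{3/2}\le\alpha_n^5/8$, and the first bound of (7.4) propagates. Also $|\tau_{n+1}-\tau_n|\le C|s_n|+C\alpha_n^5$. By Lemma 5.3 and (5.4), the $\tau_n$ stay in $[1/2,2]$ and converge.

For the second bound, let $e$ be the mean exit time from $B(0,KL)$ at level $n$, and let $S=\sup e$. Then $Z_{n+1}(0)\le L^{-2}S$. Work on $\mathcal G_n$. Within distance $10$ of the boundary, Corollary 6.3 gives
$$e\le(1-c_0)S+C\max Z_n.$$
In $B(0,KL-9)$, equation (7.3) with $\mu=2$ gives
$$|\Delta(e-\beta_n^0e-2\theta^0_n)|\le4+\delta S+2\sup|\theta_n|.$$
Here maxima and suprema are taken over $B(0,3KL)$. The maximum principle yields
$$S\le(1-c_0+CL^2\delta)S+C\max Z_n+CL^2(1+\sup|\theta_n|).$$
For $M$ large and absolute, we deduce
$$(Z_{n+1}(0)-M)_+\le CL^{-2}\max(Z_n-M)_++C\sup|\theta_n|+Z_{n+1}(0)\mathbf 1_{\mathcal G_n^c}.$$
The right side has $L^{3/2}$ norm at most $CL^{-2/3}\alpha_n^4+C_L\alpha_n^5\le\alpha_{n+1}^4$. ∎

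## 8. Invariance principle and relation with the parabolic equation

By (5.4), (6.1), (7.4) and the Borel–Cantelli lemma, the following hold almost surely for every $R$:
$$\sup_{B(0,R)}(|\beta_n|+|\theta_n|)\to0,\qquad H_n\le H_*\ \text{ and }\ Z_n\le M+1\ \text{ on }\mathbb Z^2\cap B(0,R)\text{ for large }n.\tag{8.1}$$
We freeze a realization with these properties. Let $X^\varepsilon_t=\varepsilon X_{t/\varepsilon^2}$, and let $\mathcal L^\varepsilon$ be twice its generator.

**Proposition 8.1.** *Let $V=B(x_0,\rho)$, $\mu\in\mathbb R$ and $\phi\in C(\mathbb R^2)$. The solution of $-\mathcal L^\varepsilon u^\varepsilon=\mu$ in $V$, with boundary values $\phi$, converges uniformly to the solution $u$ of $-\Delta u=\mu\tau_\infty$ with the same boundary values. The convergence is locally uniform in $x_0$.*

*Proof.* Let $\zeta$ be the exit time of $X^\varepsilon$ from $V$, so that $u^\varepsilon(x)=E_x[\phi(X^\varepsilon_\zeta)+\mu\zeta/2]$. Apply (8.1) at the level where $\varepsilon L^n\in[\rho,L\rho)$. It gives $E_x\zeta\le C_L\rho^2$ for small $\varepsilon$, so $u^\varepsilon$ is bounded.

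Fix a large integer $k$, and choose $n$ such that $\ell=\varepsilon L^n\in[L^{-k-1},L^{-k})$. Let $x\in V$ be within $10\ell$ of a boundary point $x'$. For $1\le j\le k/2$, apply Corollary 6.3 at level $n+j$, at the first time the process is at distance $L^j\ell$ from $x'$. It follows that the process reaches distance $L^2\sqrt\ell$ from $x'$ before $\zeta$ with probability at most $(1-c_0)^{k/2-1}$. By (8.1), the mean time needed to reach that distance is at most $C_L\ell$. Hence $|u^\varepsilon-u|\le\omega_k$ within $10\ell$ of $\partial V$ for small $\varepsilon$, where $\omega_k\to0$ as $k\to\infty$.

In the disc $B(x_0,\rho-9\ell)$, equation (7.3) and (8.1) show that $u^\varepsilon=v^\varepsilon+o(1)$ with $-\Delta v^\varepsilon=\mu\tau_\infty+o(1)$. Both errors are uniform as $\varepsilon\to0$ with $k$ fixed. The maximum principle gives $\limsup_\varepsilon\sup_V|u^\varepsilon-u|\le\omega_k$. Now let $k\to\infty$. ∎

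*Proof of Theorem 1.1.* Fix $\rho\in(0,1)$ and $S>0$. Let $\zeta_0=0$, and let $\zeta_{j+1}$ be the first time after $\zeta_j$ at which $X^\varepsilon$ is at distance $\rho$ from $X^\varepsilon_{\zeta_j}$. For $j\le S/\rho^2$, these positions stay in a compact set independent of $\varepsilon$.

By Proposition 8.1 with $\mu=0$, they converge in law to the random walk from $x$ whose steps are uniform on the circle of radius $\rho$.

By Proposition 8.1 with $\mu=2$ and $\phi=0$, the conditional mean of $\zeta_{j+1}-\zeta_j$ converges uniformly to $\tau_\infty\rho^2/2$. By the Markov property, its conditional second moment is at most twice the square of the largest mean exit time from the disc. It is therefore at most $C\rho^4$. Doob's inequality gives
$$\limsup_{\varepsilon\to0}E\max_{j\le S/\rho^2}\big|\zeta_j-j\tau_\infty\rho^2/2\big|^2\le CS\rho^2.$$

Between $\zeta_j$ and $\zeta_{j+1}$ the process stays within $\rho$ of $X^\varepsilon_{\zeta_j}$. Each step of the limiting walk has covariance $\frac12\rho^2I$. Let $\varepsilon\to0$ and then $\rho\to0$. Donsker's theorem gives the result, with $D=1/\tau_\infty$. ∎

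For bounded continuous $u^0$ and $f$, the probabilistic solution of (1.1) is
$$v^\varepsilon(t,x)=E_{x/\varepsilon}\Big[u^0(X^\varepsilon_t)+\int_0^tf(t-s,X^\varepsilon_s)\,ds\Big].$$

**Corollary 8.2.** *Under the assumptions of Theorem 1.1, almost surely and for all such $u^0$ and $f$, the function $v^\varepsilon$ converges locally uniformly to the bounded mild solution of*
$$\partial_tv=\tfrac D2\Delta v+f,\qquad v(0,\cdot)=u^0,$$
*on every finite time interval.*

*Proof.* Theorem 1.1 gives $v^\varepsilon(t_\varepsilon,x_\varepsilon)\to v(t,x)$ whenever $(t_\varepsilon,x_\varepsilon)\to(t,x)$. ∎

**Example 8.3.** Let $\xi$ be an $\mathbb R^2$-valued white noise on the plane. Let $\varrho$ be a smooth radial mollifier supported in $B(0,1/2)$, and put $\varrho_\varepsilon=\varepsilon^{-2}\varrho(\cdot/\varepsilon)$. The coefficients $a=I$ and $b=\lambda\,\varrho*\xi$ satisfy (H1)–(H3), with $\lambda$ replaced by a constant multiple. Moreover $\varepsilon^{-1}b(\cdot/\varepsilon)$ has the law of $\lambda\,\varrho_\varepsilon*\xi$.

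Thus, for each fixed small $\lambda$ and without any counterterm, the solutions of
$$\partial_tv=\tfrac12\Delta v+\lambda(\varrho_\varepsilon*\xi)\cdot\nabla v+f$$
converge in probability to the solution of a deterministic heat equation. On the line, a white noise drift survives the removal of the mollifier [10, 19]. In the plane, a weak white noise drift acts only through the constant $D$.

## References

[1] S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

[2] S. Armstrong, A. Bou-Rabee and T. Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335.

[3] S. Armstrong, T. Kuusi and J.-C. Mourrat. *Quantitative Stochastic Homogenization and Large-Scale Regularity.* Springer, 2019.

[4] M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* **40** (1987).

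[5] M. T. Barlow. Some remarks on the elliptic Harnack inequality. *Bull. London Math. Soc.* **37** (2005).

[6] E. Baur and E. Bolthausen. Exit laws from large balls of (an)isotropic random walks in random environment. *Ann. Probab.* **43** (2015).

[7] M. Biskup, J. Ding and S. Goswami. Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field. *Comm. Math. Phys.* **373** (2020).

[8] E. Bolthausen and O. Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. *Probab. Theory Related Fields* **138** (2007).

[9] J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. *Comm. Math. Phys.* **142** (1991).

[10] T. Brox. A one-dimensional diffusion process in a Wiener medium. *Ann. Probab.* **14** (1986).

[11] G. Cannizzaro and K. Chouk. Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. *Ann. Probab.* **46** (2018).

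[12] G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. *Ann. Probab.* **50** (2022).

[13] B. Derrida and J. M. Luck. Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension. *Phys. Rev. B* **28** (1983).

[14] D. S. Fisher. Random walks in random environments. *Phys. Rev. A* **30** (1984).

[15] F. Flandoli, E. Issoglio and F. Russo. Multidimensional stochastic differential equations with distributional drift. *Trans. Amer. Math. Soc.* **369** (2017).

[16] D. Gilbarg and N. S. Trudinger. *Elliptic Partial Differential Equations of Second Order*, 2nd ed. Springer, 1983.

[17] J. M. Luck. Diffusion in a random medium: a renormalization group approach. *Nuclear Phys. B* **225** (1983).

[18] G. C. Papanicolaou and S. R. S. Varadhan. Diffusions with random coefficients. In *Statistics and Probability: Essays in Honor of C. R. Rao.* North-Holland, 1982.

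[19] F. Russo and G. Trutnau. Some parabolic PDEs whose drift is an irregular random noise in space. *Ann. Probab.* **35** (2007), 2213–2262.

[20] J. Serrin. On the Harnack inequality for linear elliptic equations. *J. Analyse Math.* **4** (1956).

[21] A.-S. Sznitman and O. Zeitouni. An invariance principle for isotropic diffusions in random environment. *Invent. Math.* **164** (2006).
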